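\documentclass[10pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

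\begin{document}

\title{Homogenisation of the dynamical $\Phi^4_3$ model\\ with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the renormalised equation
\[
\partial_t u-\nabla\cdot A(t,x)\nabla u=-f(t,x)u^3+\xi
\]
on the three-dimensional torus is globally well posed for every bounded, measurable, uniformly elliptic coefficient field $A$, and that its solution is continuous with respect to G-convergence of $A$. In particular, periodic and stationary ergodic homogenisation hold for all times, whatever the relative size of the oscillation scale $\eps$ and the regularisation scale $\delta$. Earlier results required periodic and at least H\"older continuous coefficients. The proof expands the solution map over short time intervals and uses neither correctors nor gradient estimates.

For periodic coefficients we also show that a single constant counterterm suffices when $\eps\ll\delta$, and even when $\eps^2\ll\delta$ in the symmetric, time-independent case. When $\eps\ll\delta^{3/2}$ one can use the counterterm of the homogenised equation.
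\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The dynamical $\Phi^4_3$ model in a heterogeneous medium is formally given by
\begin{equation}\label{eq:formal}
(\partial_t-\nabla\cdot A\nabla+1)u=-fu^3+\xi\qquad\text{on }\R_+\times\T^3,
\end{equation}
where $\xi$ is space-time white noise, $A$ is uniformly elliptic and $f$ is positive. For constant $A$ and $f$, local solutions were constructed in \cite{Hai14}, see also \cite{CC18,Kup16,JP23}, and they are global by \cite{MW17,MW20}. For regular variable coefficients the counterterms become functions \cite{Sin25}.

The homogenisation of singular SPDEs was first studied in two dimensions \cite{CX23,HS23,CFX24}. We know of two results for \eqref{eq:formal}. Hairer and Singh \cite[Thm.~3.10]{HS25} consider $A(t/\eps^2,x/\eps)$, where $A$ is periodic and of class $C^\gamma$ for some $\gamma>1$. They add the correctors to a regularity structure and prove convergence to the homogenised equation up to a random time. Chen and Xu \cite{CX24} treat periodic, symmetric, time-independent and H\"older continuous $A$ by an operator dependent paracontrolled calculus, assuming that the stochastic objects converge.

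Linear homogenisation needs neither periodicity nor continuity. Its natural setting is the class of all bounded, measurable, uniformly elliptic fields with the topology of G-convergence \cite{ZKO81,JKO94}. One would like the solution to \eqref{eq:formal} to be a continuous function on this class. However, even its existence for one fixed measurable $A$ seems to be unknown. Under heat kernel assumptions alone, $\Phi^4$ equations have been solved in the Da Prato--Debussche regime \cite{CY26}, which excludes \eqref{eq:formal}. The recent calculus of \cite{Yan26} covers the linear parabolic Anderson model with symmetric, time-independent, measurable coefficients, and leaves $\Phi^4$ to future work.

In this article we prove existence and continuity on the whole class, globally in time (Theorem~\ref{thm:main}).

\subsection*{Homogenisation by sewing in time}

The approaches of \cite{HS25,CX24} describe the solution in space up to an error of order greater than $1$. For measurable $A$, solutions to the linear equation are only H\"older continuous, with an exponent that can be arbitrarily small. We therefore do not expand in space at all.

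Let $X$ be the stationary solution to the linear equation, and let $S_I$ be the map which propagates $v=u-X$ across a time interval $I$. We regard $S_I$ as a map on $L^\infty(\T^3)$ and show that
\begin{equation}\label{eq:idea}
S_I=P_I+\Phi^1_I+\Phi_I^2+\Phi_I^3+\Phi^4_I+O(|I|^{10/9}).
\end{equation}
Here $P_I$ is the linear propagator and $\Phi^k_I$ is an explicit random polynomial map of size roughly $|I|^{k/4}$. The exponent of the error is larger than $1$, so these five maps determine the solution. Their kernels are Feynman integrals built from the heat kernel, and the Gaussian upper bound suffices to estimate them, with the exception of one logarithmic divergence. After renormalisation that divergence is controlled by \emph{any} positive H\"older exponent. Homogenisation then follows from dominated convergence.

The idea of encoding a polynomial evolution equation by multilinear operators indexed by trees, and of recovering the solution by sewing, is due to Gubinelli and Tindel \cite{GT10}. Our induction over scales is a variant of Davie's argument \cite{Dav08} and of Bailleul's approximate flows \cite{Bai15}, and is close in spirit to \cite{Kup16}. The global bound rests on the observation that a large solution is nearly deterministic at its own time scale, as in \cite{MW20,CG25}. What we add is that \eqref{eq:formal} fits into such a scheme on $L^\infty$, with estimates that require only the theory of Nash and Aronson.

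\subsection{Application to concrete coefficient fields}

Theorem~\ref{thm:main} contains periodic homogenisation without any regularity assumption. It also gives stochastic homogenisation for arbitrary stationary ergodic fields (Corollary~\ref{cor:hom}), which to our knowledge is the first such result for \eqref{eq:formal}. It shows that solutions come down from infinity uniformly in the coefficients. This confirms the global existence expected in \cite[Rem.~3.15]{HS25}.

In general the counterterms are functions. For periodic coefficients and noise regularised at scale $\delta$, \cite[Thm.~3.13]{HS25} expresses their divergent part through the homogenised equation when $\eps\lesssim\delta^2$, and the introduction of that article asks for a larger range. Theorem~\ref{thm:const} does so for $\eps\ll\delta^{3/2}$. It also shows that a constant counterterm exists for $\eps\ll\delta$. If the coefficients are symmetric and independent of time, then $\eps^2\ll\delta$ is enough, so the noise may be much rougher than the medium.

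We do not prove that these ranges are optimal, and we do not give rates of convergence. We also do not treat the generalised parabolic Anderson model considered in \cite{HS25}.

\subsection{Structure of article}

Section~\ref{sec:kernels} collects the linear theory and Section~\ref{sec:main} states the results. Section~\ref{sec:sewing} is deterministic: it proves \eqref{eq:idea}, the a priori bound and a stability theorem. Section~\ref{sec:phi} contains the stochastic estimates and the proof of Theorem~\ref{thm:main}. Theorem~\ref{thm:const} is proved in Section~\ref{sec:const}.

\subsection{Notation}

Points of $\R\times\T^3$ are written $z=(t,x)$ and $w=(s,y)$, and $t_z$ is the time coordinate of $z$. We use the metric $d(z,w)=1\wedge(|x-y|+|t-s|^{1/2})$. The supremum norm is $\|\cdot\|$, and $\cC^{-\beta}$ is the H\"older--Besov space on $\T^3$. The standard heat kernel on $\T^3$ is denoted by $H_\tau$. It satisfies
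\[
H_\tau(x)\lesssim\big((\sqrt\tau+|x|)\wedge1\big)^{-3},
\]
with an additional factor $e^{-c|x|^2/\tau}$ when $\tau$ is bounded. We fix $\Lambda\ge1$ and set
\[
G(z,w)=\one_{t>s}\,e^{-(t-s)/2}H_{\Lambda(t-s)}(x-y).
\]
We enlarge $\Lambda$ finitely many times without comment. Implicit constants may depend on $\Lambda$, on a time horizon $T\in\N$ and on the exponents involved.

\section{Parabolic Operators, Heat Kernels and G-Convergence}\label{sec:kernels}

Let $\cA$ be the set of measurable $A\colon\R\times\T^3\to\R^{3\times3}$ with $|Ae|\le\Lambda|e|$ and $e\cdot Ae\ge\Lambda^{-1}|e|^2$ for all $e\in\R^3$. Symmetry is not assumed. We write $\cL_A=\partial_t-\nabla\cdot A\nabla+1$.

\subsection{Kernel estimates}

\begin{definition}\label{def:adm}
Fix $\alpha\in(0,\frac12]$. Let $\Gamma(z,w)\ge0$ be continuous on $\{t>s\}$ and zero elsewhere, and set $P_{t,s}\varphi(x)=\int\Gamma(t,x;s,y)\varphi(y)\,dy$. We call $\Gamma$ \emph{admissible} if $P_{t,\sigma}P_{\sigma,s}=P_{t,s}$ for $s<\sigma<t$, if
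\begin{equation}\label{eq:K1}
\Gamma\le\Lambda G,\qquad P_{t,s}1\ge\Lambda^{-1}\quad\text{for }0<t-s\le1,
\end{equation}
and if, whenever $s<t$ and $t_{\bar z}\le t$,
\begin{equation}\label{eq:K2}
|\Gamma(z,w)-\Gamma(\bar z,w)|\le\Lambda\Big(1\wedge\frac{d(z,\bar z)}{\sqrt{t-s}\wedge1}\Big)^{\alpha}\big(G(z,w)+G(\bar z,w)\big).
\end{equation}
\end{definition}

We use the following results of Nash, Moser and Aronson, see \cite{Aro68}. Consider the operator
\[
u\mapsto\partial_tu-\nabla\cdot(A\nabla u+Bu)+B\cdot\nabla u
\]
on $\R\times\R^3$, with $A$ elliptic as above and $B$ measurable with $|B|\le1$. Its fundamental solution obeys Gaussian upper and lower bounds for $t-s\le2$. Solutions on a backward parabolic cylinder of radius $R\le1$ have $\alpha$-H\"older seminorm at most $CR^{-\alpha}\sup|u|$ on the cylinder of half the radius. The same holds for the adjoint, and all constants depend only on $\Lambda$. Note that the terms involving $B$ add up to $-(\nabla\cdot B)u$.

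\begin{proposition}\label{prop:aronson}
Let $A\in\cA$ and $\|B\|^2\le1/(2\Lambda)$. The fundamental solution of $\cL_A-(\nabla\cdot B)$ on the torus is admissible, with constants depending only on the ellipticity of $A$. These kernels are locally equicontinuous on $\{t>s\}$.
\end{proposition}

\begin{proof}
For $t-s\le2$, \eqref{eq:K1} follows by periodisation. Solutions satisfy $\frac{d}{dt}\|u\|_{L^2}^2\le-(2-2\Lambda\|B\|^2)\|u\|_{L^2}^2\le-\|u\|_{L^2}^2$, which extends the upper bound to large times.

Let $R=\frac12(\sqrt{t-s}\wedge1)$. If $d(z,\bar z)\ge R/2$, then \eqref{eq:K2} follows from \eqref{eq:K1}. Otherwise it is the H\"older estimate on the cylinder of radius $R$ at $z$. Equicontinuity in $w$ follows from the adjoint equation.
\end{proof}

\subsection{G-convergence}

\begin{definition}
We say that $A_n\in\cA$ \emph{G-converges} to $A\in\cA$ if the propagators of $\cL_{A_n}$ and $\cL_A$ satisfy $P^n_{t,s}\varphi\to P_{t,s}\varphi$ in $\mathcal D'(\T^3)$ for all smooth $\varphi$ and all $s<t$.
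\end{definition}

By Proposition~\ref{prop:aronson} and the Arzel\`a--Ascoli theorem, this is equivalent to
\begin{equation}\label{eq:kerconv}
\Gamma_n\to\Gamma\quad\text{locally uniformly on }\{t>s\}.
\end{equation}
Every sequence has a G-convergent subsequence, after enlarging $\Lambda$ \cite{ZKO81}.

The main examples are the fields $A^\eps(t,x)=A(t/\eps^2,x/\eps)$, restricted to $x\in[0,1)^3$ and viewed as functions on $\T^3$. If $A$ is periodic \cite{BLP78}, or stationary and ergodic \cite{ZKO82}, then $A^\eps$ G-converges to a constant matrix $\bar A$, almost surely in the second case. The identification of the faces of the cube is harmless. Indeed, the cited theorems identify the weak limit of the fluxes inside the open cube, and the fluxes are bounded in $L^2$.

\subsection{The linear equation}

A \emph{regularisation at scale} $\delta\in(0,1]$ is a measurable kernel with $|\rho(t;x,y)|\le\Lambda H_{\Lambda\delta^2}(x-y)$. We set $\xi_\rho(t,x)=\int\rho(t;x,y)\,\xi(t,dy)$. A sequence $\rho_n$ is an \emph{approximate identity} if $\delta_n\to0$ and $\int\rho_n(t;x,y)\,dx\to1$ uniformly. Examples are spatial mollifiers, and the \emph{heat kernel regularisation} $\rho(t;x,y)=e^{\delta^2}\Gamma(t,x;t-\delta^2,y)$ used in \cite{HS25}.

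For admissible $\Gamma$ let
\[
K(z,w)=\int\Gamma(z;s,y')\rho(s;y',y)\,dy',\qquad X(z)=\int K(z,w)\,\xi(dw).
\]

\begin{lemma}\label{lem:cov}
Let $X$ be as above, let $\tilde X$ be built from another pair $(\tilde\Gamma,\tilde\rho)$, and set $Q(z,z')=\E X(z)\tilde X(z')$ and $D(z,z')=d(z,z')+\delta$. For $0<\theta\le\alpha$,
\begin{equation}\label{eq:cov}
|Q|\lesssim D^{-1},\qquad|Q(z,z')-Q(\bar z,z')|\lesssim d(z,\bar z)^\theta\big(D(z,z')^{-1-\theta}+D(\bar z,z')^{-1-\theta}\big).
\end{equation}
If \eqref{eq:kerconv} holds and $\rho_n$ is an approximate identity, then $\E X_n(z)X_{n'}(z')$ converges as $n,n'\to\infty$, for all $z\neq z'$.
\end{lemma}

\begin{proof}
We have $|K(z,w)|\lesssim\one_{t>s}e^{-(t-s)/2}H_{\Lambda(t-s+\delta^2)}(x-y)$. With $\sigma=t\wedge t'-s>0$, the semigroup property of $H$ gives
\begin{equation}\label{eq:KK}
\int|K(z;s,y)\tilde K(z';s,y)|\,dy\lesssim e^{-\sigma}\big((\sqrt\sigma+D(z,z'))\wedge1\big)^{-3}.
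\end{equation}
Integration over $\sigma$ gives the first bound. For the increment, \eqref{eq:K2} produces two terms of this form, each with an additional factor $d(z,\bar z)^\theta(\sigma\wedge1)^{-\theta/2}$. This gives the second bound.

Finally $K_n(z,w)\to\Gamma(z,w)$, boundedly in $y$ for fixed $s<t$. The last claim follows by dominated convergence, using \eqref{eq:KK}.
\end{proof}

In particular $X$ has a continuous version. From now on we fix $\eta\in(\frac12,\frac23)$ and write
\[
\|U\|_\eta=\sup_{0<t\le1}t^{\eta/2}\|U_t\|.
\]

\begin{lemma}\label{lem:X}
Let $\kappa>0$. The moments of $\|P_{\cdot,0}X_0\|_\eta$ are bounded uniformly in $(\Gamma,\rho)$. If $\chi\in L^\infty(\T^3)$ is deterministic, the same is true of the norm of $\chi X/\|\chi\|$ in $C([0,T];\cC^{-1/2-\kappa})$.

If \eqref{eq:kerconv} holds and $\rho_n$ is an approximate identity, then $X_n$ converges in probability in this space, and $P^n_{t,0}X_n(0)$ converges in probability in $L^\infty$ for each $t>0$.
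\end{lemma}

\begin{proof}
Let $\varphi$ be bounded by $\lambda^{-3}$ and supported in a ball of radius $\lambda$. By \eqref{eq:cov},
\[
\E X_t(\varphi)^2\lesssim\lambda^{-1},\qquad\E\big(X_t(\varphi)-X_{t'}(\varphi)\big)^2\lesssim|t-t'|^{\theta/2}\lambda^{-1-\theta}.
\]
Kolmogorov's criterion, with $\theta$ small, bounds the moments of $\chi X/\|\chi\|$ in a space that embeds compactly into $C([0,T];\cC^{-1/2-\kappa})$.

Similarly, for $t\le1$ the field $P_{t,0}X_0$ has variance $\lesssim t^{-1/2}$. By \eqref{eq:K2} its spatial increments have variance $\lesssim t^{-1/2}(|x-x'|^2/t)^\alpha$. Hence $\E\|P_{t,0}X_0\|^p\lesssim t^{-p/4-3/2}$ for large $p$. We sum over $t=2^{-j}$, using $\eta>\frac12$, and use the boundedness of $P$ for intermediate times.

By Lemma~\ref{lem:cov} and dominated convergence, $X_n(t)(\varphi)$ and $P^n_{t,0}X_n(0)(x)$ are Cauchy in $L^2(\Omega)$. The uniform bounds upgrade this to the stated convergence.
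\end{proof}

\section{Main Results on the \texorpdfstring{$\Phi^4_3$}{Phi43} Equation}\label{sec:main}

\subsection{Measurable coefficients}

Let $A\in\cA$, and let $f,m$ be measurable functions on $\R\times\T^3$ with
\begin{equation}\label{eq:fm}
\Lambda^{-1}\le f\le\Lambda,\qquad|m|\le\Lambda.
\end{equation}
Given a regularisation $\rho$, let $Q$ be the covariance of $X$ and set
\begin{equation}\label{eq:ab}
a(z)=Q(z,z),\qquad b(z)=2\int\Gamma(z,w)f(w)Q(z,w)^2\,dw.
\end{equation}
By \eqref{eq:cov}, $|a|\lesssim\delta^{-1}$ and $|b|\lesssim1+|\log\delta|$. The renormalised equation is
\begin{equation}\label{eq:ren}
\cL_Au=-f\,(u^3-3au+9bu)+mu+\xi_\rho.
\end{equation}

We specify an initial condition through its linear evolution. This is a possibly random map $U\colon(0,\infty)\to L^\infty$ with $P_{t,s}U_s=U_t$ and $\|U\|_\eta<\infty$. For example, one can take $U_t=P_{t,0}u_0$ with $u_0\in L^{3/\eta}$, or with $u_0\in X_0+L^\infty$ as in \cite{HS25}. The equation is understood in the mild sense,
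\begin{equation}\label{eq:mild}
u_t=U_t+X_t-P_{t,0}X_0+\int_0^tP_{t,\sigma}\big(-f(u^3-3au+9bu)+mu\big)_\sigma\,d\sigma.
\end{equation}

\begin{theorem}\label{thm:main}
Let $A_n\in\cA$ G-converge to $A$. Let $f_n,m_n$ satisfy \eqref{eq:fm} and converge weak-$*$ in $L^\infty$ to $f,m$, and let $\rho_n$ be an approximate identity. Let $U^n$ be initial conditions such that $\|U^n\|_\eta$ is tight and $U^n_t\to U_t$ in probability in $L^\infty$ for every $t>0$.

Then the solutions $u_n$ to \eqref{eq:ren} are global, and for every $\kappa>0$ they converge in probability in $C((0,\infty);\cC^{-1/2-\kappa})$. The limit $u[A,f,m,U]$ depends only on $\xi$ and the indicated arguments. Furthermore, the following hold.
\begin{enumerate}
\item The solution map is continuous: $u[A_n,f_n,m_n,U^n]\to u[A,f,m,U]$ in the same sense.
\item For all $p,T<\infty$ there is $C=C(\Lambda,p,T)$ such that, for every initial condition,
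\[
\E\sup_{0<t\le T}\big(t^{1/2}\|u_t-X_t\|\big)^p\le C.
\]
This holds for the solutions to \eqref{eq:ren} and for their limits.
\item If $A,f,m$ are constant, then $u[A,f,m,U]$ is the usual solution to the $\Phi^4_3$ equation.
\end{enumerate}
\end{theorem}

Taking $A_n=A$ gives a solution theory for every $A\in\cA$, independent of the regularisation. The examples of Section~\ref{sec:kernels} and the ergodic theorem give the following.

\begin{corollary}\label{cor:hom}
Let $(A,f)$ be a measurable field on $\R\times\R^3$ satisfying the above bounds. Assume that it is periodic, or that it is stationary, ergodic and independent of $\xi$. Let $\bar A$ be the homogenised matrix and $\bar f$ the mean of $f$. Let $u_{\eps,\delta}$ solve \eqref{eq:ren} with coefficients $(A^\eps,f^\eps)$, with $m=0$ and with initial value $u_0\in L^\infty$, using a mollifier or the heat kernel regularisation.

Then, along any sequence $(\eps,\delta)\to0$, $u_{\eps,\delta}$ converges in probability in $C((0,\infty);\cC^{-1/2-\kappa})$ to the solution $\bar u$ of the $\Phi^4_3$ equation with coefficients $(\bar A,\bar f)$ and initial value $u_0$. In the random case this holds for almost every realisation of $(A,f)$.
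\end{corollary}

\begin{remark}
In \cite[Sec.~6.3]{HS25} the functions \eqref{eq:ab}, defined there with a time cut-off instead of a mass, are split into explicit parts and bounded remainders. Bounded changes of the counterterm only affect $m_n$, so Theorem~\ref{thm:main} covers them. For random $A$ the functions \eqref{eq:ab} are random, compare \cite{CS25}.
\end{remark}

\begin{remark}
Let $u_n(0)=X_n(0)+v_0$ with $v_0\in L^\infty$. The proof shows that $u_n-X_n-P^n_{\cdot,0}v_0$ converges in $C([0,T];L^\infty)$, so the convergence extends to time $0$ in the sense of distributions. The lower bound on $f$ enters only through Proposition~\ref{prop:apriori}. Without it, the proof gives the corresponding statement for short times.
\end{remark}

\subsection{Constant counterterms}

Now let $A$ and $f$ be measurable and $\Z^4$-periodic, let $\eps^{-1}\in\N$ and let $u_0\in L^\infty$. Let $\rho$ be a fixed mollifier at scale $\delta$, or the heat kernel regularisation. We write $\langle\cdot\rangle$ for the average over a period cell and consider
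\begin{equation}\label{eq:const}
\cL_{A^\eps}u=-f^\eps u^3+c_{\eps,\delta}\,u+\xi_\rho,\qquad u(0)=u_0,\qquad c_{\eps,\delta}\in\R.
\end{equation}

\begin{theorem}\label{thm:const}
Let $\delta\to0$. In each of the following cases the solution to \eqref{eq:const} converges to $\bar u$ in the sense of Corollary~\ref{cor:hom}.
\begin{enumerate}
\item $\eps/\delta\to0$, and $c_{\eps,\delta}$ is suitably chosen.
\item $\eps|\log\delta|/\delta\to0$, and $c_{\eps,\delta}=\langle f^\eps(3a-9b)\rangle$.
\item $\eps^2/\delta^3\to0$, the heat kernel regularisation is used, and $c_{\eps,\delta}=\bar f(3\bar a_\delta-9\bar b_\delta)$. Here $\bar a_\delta,\bar b_\delta$ are the constants \eqref{eq:ab} for $(\bar A,\bar f)$ and its heat kernel regularisation.
\item $\eps^2/\delta\to0$, $A$ is symmetric, $A$ and $f$ do not depend on time, and $c_{\eps,\delta}$ is suitably chosen.
\end{enumerate}
\end{theorem}

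\section{Homogenisation and Sewing}\label{sec:sewing}

This section is deterministic. A \emph{system} on $[0,T]$ consists of two things. The first is a family of propagators $P_{t,s}$ with continuous non-negative kernels, such that $P_{t,\sigma}P_{\sigma,s}=P_{t,s}$ and $P_{t,s}1\le1$. The second is a collection of bounded, measurable, real functions $q_1,\dots,q_5$ and $f$, with $\Lambda^{-1}\le f\le\Lambda$. We set
\[
F_1=q_1,\qquad F_2(v)=q_2v,\qquad F_3(v)=q_3v^2+q_4,\qquad F_4(v)=-fv^3+q_5v,
\]
and $F=\sum_kF_k$, and we study
\begin{equation}\label{eq:abs}
v_t=P_{t,s}v_s+\int_s^tP_{t,\sigma}F(v)_\sigma\,d\sigma.
\end{equation}
No estimate below depends on the supremum norms of the $q_i$.

We also solve \eqref{eq:abs} from time $0$, with the first term replaced by a real initial condition $V$ with $\|V\|_\eta<\infty$. Since $3\eta/2<1$, the contraction principle gives a unique local solution with $t^{\eta/2}\|v_t\|$ bounded. It is continuous in $L^\infty$ for $t>0$, and $\|v_t-V_t\|\to0$ as $t\to0$.

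\subsection{Jets of the solution map}

Let $B_R$ be the ball of radius $R$ in \emph{complex} $L^\infty(\T^3)$. For a polynomial map $\Psi$ on this space let $\|\Psi\|=\sup_{B_1}\|\Psi(v)\|$. By the maximum principle, $\Psi$ is bounded by $R^{\deg\Psi}\|\Psi\|$ on $B_R$ for $R\ge1$.

For $I=[s,t]$ we write $P_I=P_{t,s}$, and $S_I$ for the solution map $v_s\mapsto v_t$. Replace $F$ by $\sum_k\zeta^kF_k$ with $\zeta\in\mathbb C$, and let $\Phi_I^k$ be the $k$th Taylor coefficient of the resulting solution map at $\zeta=0$. With $\phi=P_{\cdot,s}v$ and $\cI g=\int_s^\cdot P_{\cdot,\sigma}g_\sigma\,d\sigma$, we have $\Phi^0=\phi$ and
\begin{equation}\label{eq:jets}
\begin{aligned}
\Phi^1&=\cI q_1,&\Phi^3&=\cI(q_3\phi^2+q_4+q_2\Phi^1),\\
\Phi^2&=\cI(q_2\phi),&\Phi^4&=\cI(-f\phi^3+q_5\phi+2q_3\phi\Phi^1+q_2\Phi^2).
\end{aligned}
\end{equation}
Thus $\Phi^k_I$ has degree at most $k-1$ for $k\ge1$. Let $\cT_I(v)=-\cI(f\phi^3)_t$, so that $\Phi^4_I-\cT_I$ is linear. We set $\Phi_I[\zeta]=\sum_{k=0}^4\zeta^k\Phi_I^k$ and $\Phi_I=\Phi_I[1]$. If $J,J'$ are the left and right halves of $I$, the flow property gives
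\begin{equation}\label{eq:chen}
\Phi_{J'}[\zeta]\circ\Phi_J[\zeta]=\Phi_I[\zeta]+O(\zeta^5).
\end{equation}

A \emph{point of level} $j\ge0$ is an element of $2^{-j}\Z\cap[0,T]$, and a \emph{dyadic interval} joins two consecutive points of some level. We fix $\gamma=2/9$ and define
\[
\cN=1\vee\sup_{I\text{ dyadic}}\max\bigg\{\frac{\|\Phi^1_I\|}{|I|^{\gamma}},\frac{\|\Phi^2_I\|}{|I|^{2\gamma}},\frac{\|\Phi^3_I\|}{|I|^{3\gamma}},\frac{\|\Phi^4_I-\cT_I\|}{|I|^{4\gamma}}\bigg\},
\]
\[
E(h,M)=\cN\,(h^\gamma+h^{2\gamma}M+h^{3\gamma}M^2)+hM^3.
\]

\begin{proposition}\label{prop:step}
There are $\omega_0\in(0,1]$ and $C$, depending only on $\Lambda$, with the following property. Let $M\ge\cN^3$, and let $I$ be dyadic with $\omega=M^2|I|\le\omega_0$.
\begin{enumerate}
\item[(a)] The map $S_I$ is defined on $B_{4M}$, and there $\|S_Iv-\Phi_Iv\|\le CM\omega^{5\gamma}$.
\item[(b)] On $B_{3M}$ it is Lipschitz with constant $1+C\omega^\gamma$.
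\item[(c)] If $s$ is the left endpoint of $I$ and $\|v_s\|\le M$, then for $s\le t\le(s+2|I|)\wedge T$,
\[
\|v_t-P_{t,s}v_s\|\le CE(|I|,M)\qquad\text{and}\qquad\|v_t\|\le2M.
\]
\item[(d)] For a second system with $\tilde\cN^3\le M$, and every $i\in\N$,
\[
\sup_{B_M}\|S_Iv-\tilde S_Iv\|\le C2^i\Big(M(2^{-i}\omega)^{5\gamma}+\max_J\sup_{B_{2M}}\|\Phi_Jv-\tilde\Phi_Jv\|\Big),
\]
where $J$ runs over the dyadic subintervals of $I$ of length $2^{-i}|I|$.
\end{enumerate}
\end{proposition}

\begin{proof}
We measure functions in units of $M$. That is, we conjugate all maps by $v\mapsto Mv$ and keep their names. The bounds defining $\cN$ are then multiplied by at most $M^{-1},1,M,1$ respectively. Since $|I|=\omega M^{-2}$ and $1-6\gamma=-\frac13$, the rescaled maps satisfy
\begin{equation}\label{eq:rescaled}
\|\Phi^k_I-\one_{k=4}\cT_I\|\le\cN M^{-1/3}\omega^{k\gamma}\le\omega^{k\gamma}\quad(1\le k\le4),\qquad\|\cT_I\|\le\Lambda\omega.
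\end{equation}
In the same way, $E(|I|,M)\le4M\omega^\gamma$.

By \eqref{eq:rescaled} and Cauchy's estimate, the supremum and the Lipschitz constant of $\Phi_I-P_I$ on $B_6$ are at most $C_1\omega^\gamma$. For $v\in B_5$, the difference $\Phi_{J'}[\zeta](\Phi_J[\zeta]v)-\Phi_I[\zeta]v$ is a polynomial in $\zeta$. It is bounded by a constant $C_2\ge1$ on $|\zeta|\le\omega^{-\gamma}$. By \eqref{eq:chen} and the Schwarz lemma,
\begin{equation}\label{eq:defect}
\|\Phi_{J'}\Phi_Jv-\Phi_Iv\|\le C_2\omega^{5\gamma}.
\end{equation}

Set $r_I=5-(C_1+1)(1-2^{-\gamma})^{-1}\omega^\gamma$ and $C_3=2C_2/(1-2^{1-5\gamma})$. Note that $5\gamma>1$. Choose $\omega_0$ so small that
\[
r_I\ge4,\qquad C_3\omega_0^{4\gamma}\le1,\qquad2^{-5\gamma}(2+C_1\omega_0^\gamma)\le\tfrac12(1+2^{1-5\gamma}).
\]
We claim that $S_I$ is defined and holomorphic on $B_{r_I}$, with $\|S_Iv-\Phi_Iv\|\le C_3\omega^{5\gamma}$.

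If $I$ is short enough, depending on $M$ and the $\|q_i\|$, this follows by Picard iteration. Indeed, both $S_Iv$ and $\Phi_Iv$ equal $P_Iv+\cI F(\phi)+O(|I|^2)$, and $5\gamma<2$.

Now assume the claim for the halves $J,J'$ of $I$, and let $v\in B_{r_I}$. Then $S_Jv$ and $\Phi_Jv$ have norm at most $r_I+(C_1+1)\omega^\gamma=r_{J'}$. So $S_Iv=S_{J'}S_Jv$ is defined, and
\[
S_Iv-\Phi_Iv=(S_{J'}-\Phi_{J'})S_Jv+(\Phi_{J'}S_Jv-\Phi_{J'}\Phi_Jv)+(\Phi_{J'}\Phi_Jv-\Phi_Iv).
\]
Since $P_{J'}$ is a contraction, \eqref{eq:defect} bounds this by
\[
(2+C_1\omega^\gamma)\,C_3(\omega/2)^{5\gamma}+C_2\omega^{5\gamma}\le C_3\omega^{5\gamma}.
\]
The claim follows by induction over the levels, and (a) is proved. Part (b) is Cauchy's estimate for $S_I-P_I$, which is $O(\omega^\gamma)$ on $B_4$.

We return to the original units. Since $M\omega^{5\gamma}\le|I|M^3$, part (a) shows that $\|S_Iv-P_Iv\|\lesssim E(|I|,M)$ on $B_{4M}$. If $t$ in (c) is a dyadic rational, then $[s,t]$ is a union of dyadic intervals of length at most $|I|$, with at most two of each length. We have $E(2^{-i}|I|,M)\le2^{-i\gamma}E(|I|,M)$, so the errors are summable. After decreasing $\omega_0$, the solution stays in $B_{2M}$ along the way. This proves (c), by continuity in $t$.

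For (d), let $R_l=M\big(1+C'\sum_{l'=1}^l(2^{-l'}\omega)^\gamma\big)$. We take $C'$ so large that both solution maps on intervals of length $2^{-l-1}|I|$ send $B_{R_l}$ into $B_{R_{l+1}}$, and $\omega_0$ so small that $R_l\le2M$. Let $\Delta_l$ be the maximum of $\|S_Jv-\tilde S_Jv\|$ over $v\in B_{R_l}$ and dyadic $J\subset I$ of length $2^{-l}|I|$. Splitting $J$ in half and using (b), we get
\[
\Delta_l\le\big(2+C(2^{-l}\omega)^\gamma\big)\Delta_{l+1}.
\]
Hence $\Delta_0\lesssim2^i\Delta_i$, and we bound $\Delta_i$ by (a).
\end{proof}

\subsection{An a priori bound}

\begin{proposition}\label{prop:apriori}
For every initial condition $V$, the solution exists on $(0,T]$ and satisfies $\|v_t\|\le C(t^{-1/2}+\cN^3)$, where $C$ depends only on $\Lambda$.
\end{proposition}

\begin{proof}
Let $v$ be real with $\|v\|\le M$. Let $I=[s,t]$ have length $h$, and assume $\omega=M^2h\le1/(3\Lambda)$. Since $P_{t,\sigma}\phi_\sigma=P_Iv$,
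\[
P_Iv+\cT_I(v)=\frac1h\int_s^tP_{t,\sigma}\big(\phi_\sigma-hf\phi_\sigma^3\big)\,d\sigma.
\]
The function $y\mapsto y-hfy^3$ is odd and increasing on $[-M,M]$. So the right-hand side is bounded by $M(1-\omega/\Lambda)$. For dyadic $I$, Proposition~\ref{prop:step}(a) and \eqref{eq:rescaled} then give
\[
\|S_Iv\|\le M\big(1-\omega/\Lambda+4\cN M^{-1/3}+C\omega^{5\gamma}\big).
\]
Fix $\omega_1\le\omega_0\wedge1/(3\Lambda)$ with $C\omega_1^{5\gamma-1}\le1/(4\Lambda)$. Set $M_*=(32\Lambda\cN/\omega_1)^3$ and $c=\omega_1/(4\Lambda)$. We obtain
\begin{equation}\label{eq:decay}
\|S_Iv\|\le(1-c)M\qquad\text{if }\|v\|\le M,\quad M\ge M_*,\quad M^2|I|\in[\omega_1/2,\omega_1].
\end{equation}

Let $M_j=(\omega_12^j)^{1/2}$, let $j_*$ be minimal with $M_{j_*}\ge M_*$, and let $L\in\N$ satisfy $(1-c)^L\le2^{-1/2}$. We claim that for all $j\ge j_*$,
\begin{equation}\label{eq:Hj}
\|v_t\|\le M_j\quad\text{at all points $t\ge L2^{-j}$ of level $j$.}
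\end{equation}
For large $j$ this holds at $t=L2^{-j}$, because the local solution is $O(t^{-\eta/2})$ and $\eta<1$. By \eqref{eq:decay} it then holds at all later points. In particular the solution is global.

Suppose that \eqref{eq:Hj} holds for some $j>j_*$. We apply \eqref{eq:decay} on intervals of level $j$, with $M\in[M_{j-1},M_j]$. After $L$ more steps, that is at time $L2^{-(j-1)}$, the norm is at most $M_{j-1}$. It stays so at all later points of level $j$. This proves \eqref{eq:Hj} for $j-1$.

Given $t$, take the smallest $j\ge j_*$ with $L2^{-j}\le t$. Proposition~\ref{prop:step}(c) gives $\|v_t\|\le2M_j\lesssim t^{-1/2}+\cN^3$.
\end{proof}

\subsection{An abstract stability theorem}

\begin{theorem}\label{thm:stab}
Consider two sequences of systems with initial conditions. We suppress the index $n$ and distinguish the sequences by a tilde. Assume that $\cN,\tilde\cN,\|V\|_\eta,\|\tilde V\|_\eta\le R$, and that as $n\to\infty$:
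\begin{itemize}
\item $\|\Phi^k_I-\tilde\Phi^k_I\|\to0$ for $1\le k\le4$ and every dyadic $I$;
\item $\sup_{t-s\ge\tau}\|P_{t,s}-\tilde P_{t,s}\|\to0$ for every $\tau>0$;
\item $\|V_t-\tilde V_t\|\to0$ for $t=2^{-j}$, $j\in\N$.
\end{itemize}
Then $(v-V)-(\tilde v-\tilde V)\to0$ uniformly on $(0,T]$, and $v-\tilde v\to0$ uniformly on $[\tau,T]$ for every $\tau>0$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:step}(d), letting first $n$ and then $i$ tend to infinity,
\begin{equation}\label{eq:Sconv}
\sup_{B_M}\|S_Iv-\tilde S_Iv\|\to0\qquad\text{if }M\ge R^3\text{ and }M^2|I|\le\omega_0.
\end{equation}

We first treat small times. Set $t_j=2^{-j}$, $I_j=[t_j,2t_j]$, $M'_j=2R^3t_j^{-\eta/2}$ and $\omega'_j=(M_j')^2t_j=4R^6t_j^{1-\eta}$. Since $\eta<\frac23=3\gamma$,
\[
E(t_j,M'_j)\le C_Rt_j^\beta,\qquad\beta=\tfrac19\wedge(\tfrac23-\eta)>0.
\]
Let $e_j=\|v_{t_j}-V_{t_j}\|$. If $e_j\le1$ and $\omega_j'\le\omega_0$, then $\|v_{t_j}\|\le M'_j$, and Proposition~\ref{prop:step}(c) gives
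\[
\|v_t-V_t\|\le e_j+C_Rt_j^\beta\qquad\text{for }t\in I_j.
\]
We know that $e_j\to0$ as $j\to\infty$. By downward induction there is $j_0=j_0(R)$ such that
\begin{equation}\label{eq:layer}
\|v_t-V_t\|\le C_Rt^\beta\le1\qquad\text{for }t\le t_{j_0},
\end{equation}
and the same holds for $\tilde v$.

Let $d_j=\limsup_n\|v_{t_j}-\tilde v_{t_j}\|$. Then $d_j\le2C_Rt_j^\beta$ by \eqref{eq:layer}. By Proposition~\ref{prop:step}(b) and \eqref{eq:Sconv} we also have $d_{j-1}\le(1+C(\omega_j')^\gamma)d_j$ for $j>j_0$. Since $\sum_j(\omega'_j)^\gamma<\infty$, it follows that $d_j=0$ for all $j\ge j_0$.

Now fix $i\ge j_0$. By Proposition~\ref{prop:apriori} both solutions are bounded on $[t_i,T]$ by some $M\ge R^3$, uniformly in $n$. Let $j>i$ satisfy $M^22^{-j}\le\omega_0$. Finitely many applications of (b) and \eqref{eq:Sconv} show that $v_s-\tilde v_s\to0$ at every point $s\ge t_i$ of level $j$. For $t\ge2t_i$, choose such a point with $2^{-j}\le t-s\le2^{1-j}$. By (c),
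\[
\|v_t-\tilde v_t\|\le C_{M}2^{-j\gamma}+\|v_s-\tilde v_s\|+M\|P_{t,s}-\tilde P_{t,s}\|.
\]
Letting $n$ and then $j$ tend to infinity gives the second claim. The hypotheses imply that $V-\tilde V\to0$ uniformly on $[\tau,T]$. Together with \eqref{eq:layer}, this gives the first claim.
\end{proof}

\section{Application to the \texorpdfstring{$\Phi^4_3$}{Phi43} Equation}\label{sec:phi}

Equation \eqref{eq:mild} makes sense for any admissible kernel, and Section~\ref{sec:const} needs this generality. We call a sequence $(\Gamma_n,\rho_n,f_n,m_n)$ \emph{convergent} if \eqref{eq:kerconv} holds, $\rho_n$ is an approximate identity, and $f_n,m_n$ converge weak-$*$. The constants $\Lambda$ and $\alpha$ are fixed along the sequence.

\subsection{Abstract formulation of the equation}

Let $X_1=X$, $X_2=X^2-a$ and $X_3=X^3-3aX$. In this section subscripts $1,2,3$ on $X$ denote these Wick powers. The remainder $v=u-X$ solves \eqref{eq:abs} with $V=U-P_{\cdot,0}X(0)$ and
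\[
q_1=-fX_3,\quad q_2=-3fX_2,\quad q_3=-3fX,\quad q_4=(m-9fb)X,\quad q_5=m-9fb.
\]

Fix a dyadic interval $I=[s,t]$ of length $h=\lambda^2$. For $x,y\in\T^3$ let
\[
o=(t,x),\qquad o_y=(s,y),\qquad\psi(z)=\Gamma(o,z),\qquad\phi_y(z)=\Gamma(z,o_y).
\]
Below, $z$ and $w$ are integrated over $I\times\T^3$ unless stated otherwise. By \eqref{eq:jets}, the kernels of the homogeneous parts of the jets are
\[
\Phi^1=-W_1,\quad\Phi^2=-3W_2,\quad\Phi^3=-3W_3+W_4+3W_5,\quad\Phi^4=-W_6+W_7+6W_8+9W_9,
\]
where
\begin{align*}
W_1&=\int\psi fX_3,&W_2&=\int\psi fX_2\phi_y,&W_3&=\int\psi fX\phi_{y_1}\phi_{y_2},\\
W_4&=\int\psi mX,&W_6&=\int\psi f\phi_{y_1}\phi_{y_2}\phi_{y_3},&W_7&=\int\psi m\phi_y,
\end{align*}
and
\begin{align*}
W_5&=\iint(\psi fX_2)(z)\,\Gamma(z,w)\,(fX_3)(w)-3\int\psi fbX,\\
W_8&=\iint(\psi fX\phi_y)(z)\,\Gamma(z,w)\,(fX_3)(w),\\
W_9&=\iint(\psi fX_2)(z)\,\Gamma(z,w)\,(fX_2\phi_y)(w)-\int\psi fb\,\phi_y.
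\end{align*}
Each kernel acts by integration against one copy of $v$ in each of its $y$ variables. The corresponding map therefore has norm at most $\sup_x\|W(x;\cdot)\|_{L^1(dy)}$.

\subsection{Convergence of the renormalised jets}

\begin{lemma}\label{lem:moment}
Let $\theta=\alpha/2$, and replace $\psi$ by any deterministic function with
\begin{equation}\label{eq:psi}
|\psi(z)|\le\big(h/(t-t_z)\big)^{\theta/2}G(o,z).
\end{equation}
Then each kernel $W$ contributing to $\Phi^k$ satisfies
\[
\int\|W\|_{L^2(\Omega)}\,dy\lesssim h^{k/4}(1+|\log h|).
\]
\end{lemma}

\begin{proof}
The bounds on $W_6$ and $W_7$ follow from $\int|\psi|\lesssim h$ and $\int\phi_y\,dy\lesssim1$. For the other kernels we use Wick's formula
\[
X_i(z)X_j(w)=\sum_\ell\ell!\binom i\ell\binom j\ell Q(z,w)^\ell\;{:}X(z)^{i-\ell}X(w)^{j-\ell}{:}\,.
\]
The integral of a deterministic function $F$ against ${:}X(z)^iX(w)^j{:}$ is the multiple Wiener integral of $\iint F(z,w)\,K(z,\cdot)^{\otimes i}\otimes K(w,\cdot)^{\otimes j}$. Its second moment is at most $(i+j)!$ times the squared norm of this function, which is
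\begin{equation}\label{eq:var}
\int F(z,w)F(z',w')\,Q(z,z')^iQ(w,w')^j.
\end{equation}
We may split $F$ into finitely many regions and estimate each part separately.

\paragraph{Scaling.}
Let $\Theta_a(z,w)=(1\wedge d(z,w)/\lambda)^{-a}$. Up to constants, we have the bounds
\[
|\psi|\le\lambda^{-3}\Theta_{3+\theta}(o,\cdot),\qquad\Gamma\le\lambda^{-3}\Theta_3,\qquad|Q|\le\lambda^{-1}\Theta_1,
\]
and the first two carry Gaussian factors at scale $\lambda$. Every integration variable is joined to $o$ by a chain of at most three such kernels. Hence the Gaussian factors provide a weight $\vartheta(y)=e^{-c|y-x|^2/h}$ in the space coordinate of each variable.

We normalise the measures as $\mu(dz)=\lambda^{-5}\vartheta\,dz$ and $\lambda^{-3}\vartheta\,dy$. Both have bounded mass. What remains is a factor $\lambda^2$ for each vertex $z$ or $w$, and a factor $\lambda^{-1/2}$ for each occurrence of $X$. For each kernel the product of these factors is $h^{k/4}$. It thus suffices to show that the normalised integrals are bounded.

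Balls of radius $r\lambda$ have $\mu$-measure $\lesssim r^5$. This gives the usual convolution bound
\begin{equation}\label{eq:conv}
\int\Theta_a(z,w)\Theta_{a'}(w,z')\,\mu(dw)\lesssim\Theta_{a''}(z,z')\qquad\text{if }a,a'\in[0,5),\ a''\ge0,\ a''>a+a'-5.
\end{equation}
Applying it twice we obtain, uniformly in the point $\tilde o$,
\begin{equation}\label{eq:one}
\iint\Theta_a(\tilde o,z)\Theta_i(z,z')\Theta_a(z',\tilde o)\,\mu(dz)\mu(dz')\lesssim1\qquad\text{if }a,i\in[0,5),\ 2a+i<10.
\end{equation}
Since $\theta\le\frac14$, this applies to $a=3+\theta$ and every $i\le3$.

\paragraph{One vertex.}
The bound \eqref{eq:one} covers $W_1$ and $W_4$. Since $d(o,o_y)\ge\lambda$, at least one factor in $\Theta_{3+\theta}(o,z)\Theta_3(z,o_y)$ is bounded. So \eqref{eq:one} also covers $W_2$.

For $W_3$, both factors $\Theta_3(z,o_{y_i})$ are bounded in the region $d(z,o)\le\lambda/2$. Outside this region $\Theta_{3+\theta}(o,z)$ is bounded, and by symmetry we may assume that $d(z,o_{y_1})\le d(z,o_{y_2})$. Then
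\[
\Theta_3(z,o_{y_1})\Theta_3(z,o_{y_2})\lesssim\Theta_{7/2}(z,o_{y_1})\,\Theta_{5/2}(o_{y_1},o_{y_2}).
\]
We apply \eqref{eq:one} with $(a,i)=(\frac72,1)$. The last factor is integrable in $y_2$ because $\frac52<3$.

\paragraph{Two vertices, $\ell\le1$.}
Here $(i,j)$ is $(2,3)$, $(1,3)$ or $(2,2)$, and the edge between $z$ and $w$ is bounded by $\Theta_{3+\ell}$. Two applications of \eqref{eq:conv}, with $a''=\frac54$ and then $a''=\frac12$, give
\[
\iint\Theta_{3+\ell}(z,w)\,\Theta_{3-\ell}(w,w')\,\Theta_{3+\ell}(w',z')\,\mu(dw)\mu(dw')\lesssim\Theta_{1/2}(z,z').
\]
For $W_5$ we conclude by \eqref{eq:one}, with middle exponent $i-\ell+\frac12\le\frac52$. The same works for $W_8$, after treating $\psi\phi_y$ as in $W_2$.

For $W_9$, the function $F$ is bounded by $\Theta_{3+\theta}(o,z)\Theta_{3+\ell}(z,w)\Theta_3(w,o_y)$. Again $d(o,o_y)\ge\lambda$, so at least one of the three factors is bounded. If it is the last one, we argue as for $W_5$. If it is the first one, we do the same with the roles of $z$ and $w$ exchanged. If it is the middle one, \eqref{eq:var} is bounded by a product of two integrals of the form \eqref{eq:one}.

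\paragraph{Two vertices, $\ell=2$.}
Let $\Sigma(z,w)=2\Gamma(z,w)f(w)Q(z,w)^2$. Then $|\Sigma|\lesssim Gd^{-2}$, and $b(z)=\int_{\R\times\T^3}\Sigma(z,w)\,dw$.

Since $\phi_y$ vanishes before time $s$, the remaining part of $W_9$ is the deterministic kernel
\[
\int(\psi f)(z)\int_{\R\times\T^3}\Sigma(z,w)\big(\phi_y(w)-\phi_y(z)\big)\,dw\,dz.
\]
By \eqref{eq:K2}, $\int|\phi_y(w)-\phi_y(z)|\,dy\lesssim(1\wedge d(z,w)/\sqrt{t_z-s})^\alpha$ for $t_w<t_z$. Integrating this against $|\Sigma|$ gives at most a multiple of $1+|\log(t_z-s)|$. Integrating against $|\psi|$ then gives $h(1+|\log h|)$.

The remaining part of $W_5$ is three times
\[
\iint(\psi f)(z)\,\Sigma(z,w)\big(X(w)-X(z)\big)-\int(\psi f\varsigma X)(z),\qquad\varsigma(z)=\int_{t_w<s}\Sigma(z,w)\,dw.
\]
We have $|\varsigma(z)|\lesssim1+|\log(t_z-s)|$ and $|Q(z,z')|\lesssim|t_z-t_{z'}|^{-1/2}$. After integrating out the space variables, we see that the second term has variance $\lesssim h^{3/2}(1+|\log h|)^2$.

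For the first term we apply \eqref{eq:cov} with exponent $2\theta$, once in each variable, and take the geometric mean of the two bounds. This gives
\[
\big|\E\big(X(w)-X(z)\big)\big(X(w')-X(z')\big)\big|\lesssim d(z,w)^\theta d(z',w')^\theta\sum_{\substack{\hat z\in\{z,w\}\\\hat z'\in\{z',w'\}}}d(\hat z,\hat z')^{-1-2\theta}.
\]
The edges $\Sigma$ are thereby improved to $\Theta_{5-\theta}$, and the total power of $\lambda$ is unchanged. By \eqref{eq:conv}, the integral over $w$ and $w'$ is bounded by $\Theta_{3/2}(z,z')$. We conclude by \eqref{eq:one}.
\end{proof}

\begin{proposition}\label{prop:jets}
For every $p<\infty$, $\E\cN^p$ is bounded uniformly over admissible kernels, regularisations and functions $f,m$ satisfying \eqref{eq:fm}. Along a convergent sequence, each $\Phi^k_I$ is Cauchy in probability for the norm $\|\cdot\|$.
\end{proposition}

\begin{proof}
By \eqref{eq:K1}, $\Gamma(o,\cdot)$ is a multiple of a function satisfying \eqref{eq:psi}. By \eqref{eq:K2},
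\[
(\lambda/|x-x'|)^\theta\big(\Gamma(t,x;\cdot)-\Gamma(t,x';\cdot)\big)
\]
is a multiple of a sum of two such functions, centred at $x$ and $x'$. Lemma~\ref{lem:moment}, hypercontractivity and Minkowski's inequality therefore bound all moments of $x\mapsto W(x;\cdot)\in L^1(dy)$ and of its increments. We apply Kolmogorov's criterion on $O(\lambda^{-3})$ cubes of side $\lambda$. For large $p$ this yields
\[
\E\sup_x\|W(x;\cdot)\|_{L^1}^p\lesssim h^{-3/2}\,h^{pk/4}(1+|\log h|)^p,
\]
together with a uniform moment bound on a H\"older norm in $x$. There are $T/h$ dyadic intervals of length $h$, and $\gamma<\frac14$. Summing over all of them bounds $\E\cN^p$.

Now fix $I$ and $x$, and consider a convergent sequence. The proof of Lemma~\ref{lem:moment} writes $W$ as a finite sum of multiple Wiener integrals and deterministic terms. Consider one random term, and the inner product of its Wiener kernels for two indices $n,n'$. This is the integral \eqref{eq:var}, or its analogue for $\ell=2$, with $Q(z,z')$ and $Q(w,w')$ replaced by cross-covariances.

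Its integrand has two factors. The first is a product of functions $f_n,m_n,f_{n'},m_{n'}$ evaluated at \emph{distinct} integration variables. It converges weak-$*$ on the product space. The second is built from heat kernels and covariances, and converges almost everywhere by \eqref{eq:kerconv} and Lemma~\ref{lem:cov}. For almost every $y$ it is dominated by the integrable majorant used above, so it converges in $L^1$.

Hence the inner products converge as $n,n'\to\infty$, and the term is Cauchy in $L^2(\Omega)$ for almost every $y$. The deterministic terms converge by the same argument. The majorants are integrable in $y$, so $\E\|W_n(x;\cdot)-W_{n'}(x;\cdot)\|_{L^1}\to0$. The uniform H\"older bound makes this convergence uniform in $x$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proposition}\label{prop:general}
Let $(\Gamma_n,\rho_n,f_n,m_n)$ be a convergent sequence, and let $U^n$ be as in Theorem~\ref{thm:main}. Then the solutions to \eqref{eq:mild} are global and satisfy the bound in Theorem~\ref{thm:main}(2). Moreover, $v_n=u_n-X_n$ converges in probability in $C((0,\infty);L^\infty)$. The limits of $v_n$ and $X_n$ depend only on $\xi$ and $(\Gamma,f,m,U)$.
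\end{proposition}

\begin{proof}
Fix $T$. We first reduce to the case $P_{t,s}1\le1$. By \eqref{eq:K1}, the function $\chi_t=P_{t,-1}1$ is bounded above and below on $[0,T]\times\T^3$. Along the sequence it converges uniformly.

The function $v/\chi$ solves an equation of the form \eqref{eq:abs}, with coupling $f\chi^2$. Its propagators $\chi_t^{-1}P_{t,s}\chi_s$ preserve constants, and its jets are $\chi_t^{-1}\Phi^k_I(\chi_s\,\cdot\,)$. This change of variables preserves all our bounds up to constants, and all convergence statements. So Section~\ref{sec:sewing} applies. Global existence and the moment bound follow from Propositions~\ref{prop:apriori} and~\ref{prop:jets}.

Take two sequences of indices $n_l,n_l'\to\infty$. By \eqref{eq:kerconv}, Lemma~\ref{lem:X} and Proposition~\ref{prop:jets}, the countably many convergence hypotheses of Theorem~\ref{thm:stab} hold in probability. Along a subsequence they hold almost surely. Let $\Omega_{l,R}$ be the event that $\cN$ and $\|V\|_\eta$ are at most $R$ for both $n_l$ and $n_l'$. Theorem~\ref{thm:stab} shows that, along this subsequence,
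\[
\one_{\Omega_{l,R}}\sup_{\tau\le t\le T}\|v_{n_l}(t)-v_{n'_l}(t)\|\to0\qquad\text{almost surely.}
\]
By tightness, $\mathbb P(\Omega_{l,R})\to1$ as $R\to\infty$, uniformly in $l$. Hence $v_n$ is Cauchy in probability. The convergence of $X_n$ is Lemma~\ref{lem:X}.

Two sequences with the same limiting data can be interlaced into one convergent sequence. They therefore have the same limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The convergence follows from Propositions~\ref{prop:aronson} and~\ref{prop:general}. So does Item~2, using Fatou's lemma for the limits.

For Item~1, choose for each $n$ a mollifier at scale $\delta_n\le1/n$. We take $\delta_n$ so small that the solution to \eqref{eq:ren} with data $(A_n,f_n,m_n,U^n)$ is within $1/n$ of $u[A_n,f_n,m_n,U^n]$, in a metric for convergence in probability. These regularised solutions converge to $u[A,f,m,U]$ by what we have just proved.

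For Item~3, take constant coefficients and a mollifier. Then $a$ and $b$ are constants, and \eqref{eq:ren} is the standard approximation of the $\Phi^4_3$ equation, as in \cite{CC18,MW17}.
\end{proof}

\section{Identification of Constant Counterterms}\label{sec:const}

We now prove Theorem~\ref{thm:const}. Write $\fc=3a-9b$, so that the counterterm in \eqref{eq:ren} is $f^\eps\fc\,u$. Its oscillating part has size up to $1/\delta$ and cannot be treated as a term $mu$. We move it into the linear operator instead. This changes $\fc$, and so leads to a fixed point problem. In this section, periodic means periodic with respect to $\eps^2\Z\times\eps\Z^3$.

\subsection{Oscillating potentials}

For a bounded periodic function $g$ with $\langle g\rangle=0$, let $\Gamma^g$ be the fundamental solution of $\cL_{A^\eps}-g$.

\begin{lemma}\label{lem:pot}
There is $\epsilon_0>0$ such that the kernels $\Gamma^g$ with $\eps\|g\|\le2\epsilon_0$ are admissible, with uniform constants. If $\eps\|g\|,\eps\|g'\|\le\epsilon_0$, then
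\begin{equation}\label{eq:Lip}
|\Gamma^g-\Gamma^{g'}|(z,w)\lesssim\eps\|g-g'\|\,(\sqrt{t-s}\wedge1)\,G(z,w).
\end{equation}
\end{lemma}

\begin{proof}
Write $g=\nabla\cdot B+\partial_tk$, where $k(t)$ is a primitive of the spatial mean of $g$ and $B=\nabla\Delta^{-1}(g-\partial_tk)$. Then $\|B\|\lesssim\eps\|g\|$ and $\|k\|\le\eps^2\|g\|$. Moreover, $|k(t)-k(t')|\lesssim\eps\|g\||t-t'|^{1/2}$. Since $\Gamma^g=e^{k(t)-k(s)}\Gamma^{\nabla\cdot B}$, admissibility follows from Proposition~\ref{prop:aronson}.

Let $\tau=t-s$. We claim that $\Gamma^g(z,w)\lesssim G(z,w)$ under the weaker condition $\eps\|g\|(\sqrt\tau\wedge1)\le2\epsilon_0$. For $\tau\ge1$ this has just been shown. For $\eps^2\le\tau\le1$, parabolic rescaling to $\tau=1$ replaces $B$ by $\sqrt\tau B$, and $\|k\|\le2\epsilon_0$. So Aronson's bound applies. For $\tau\le\eps^2$ we use $\Gamma^g\le e^{\tau\|g\|}\Gamma^0$.

By the Feynman--Kac formula, $g\mapsto\Gamma^g(z,w)$ is convex. A convex function with values in $[0,L]$ on a ball of radius $2R$ is $L/R$-Lipschitz on the concentric ball of radius $R$. This gives \eqref{eq:Lip}.
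\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:const}, Items 1 and 2]
Keep $\rho$ fixed. Let $Q[g]$ and $\fc[g]$ be the covariance and the counterterm for the kernel $\Gamma^g$, where $\eps\|g\|\le\epsilon_0$. The function $\fc[g]$ is periodic and $\|\fc[g]\|\lesssim1/\delta$.

By \eqref{eq:Lip}, the difference $Q[g]-Q[g']$ is estimated as in \eqref{eq:KK}, with an additional factor $\eps\|g-g'\|((\sqrt\sigma+D)\wedge1)$. It is therefore bounded by a multiple of $\eps\|g-g'\|(1+|\log\delta|)$. Inserting this and \eqref{eq:Lip} into \eqref{eq:ab}, we find
\begin{equation}\label{eq:cLip}
\|\fc[g]-\fc[g']\|\lesssim\eps(1+|\log\delta|)\,\|g-g'\|.
\end{equation}
When $\eps/\delta$ is small, the map $g\mapsto\langle f^\eps\fc[g]\rangle-f^\eps\fc[g]$ is thus a contraction of the ball $\{\eps\|g\|\le\epsilon_0\}$ into itself. Its fixed point $g$ satisfies $\|g\|\lesssim1/\delta$.

Set $c_{\eps,\delta}=\langle f^\eps\fc[g]\rangle$. Then \eqref{eq:const} reads
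\[
(\cL_{A^\eps}-g)u=-f^\eps u^3+f^\eps\fc[g]\,u+\xi_\rho,
\]
which is \eqref{eq:mild} for the kernel $\Gamma^g$ with $m=0$. By \eqref{eq:Lip}, $|\Gamma^g-\Gamma^0|\lesssim(\eps/\delta)G$. Hence $\Gamma^g$ converges to the homogenised kernel $\bar\Gamma$, and Proposition~\ref{prop:general} gives Item~1.

By \eqref{eq:cLip}, $c_{\eps,\delta}$ differs from $\langle f^\eps\fc[0]\rangle$ by $O(\eps(1+|\log\delta|)/\delta)$. In the regime of Item~2 this tends to zero, so it can be absorbed into $m$.
\end{proof}

\subsection{The homogenised counterterm}

Let $\Pi_\eps=e^{t-s}\Gamma^0$ and $\bar\Pi=e^{t-s}\bar\Gamma$ be the kernels without mass. By \cite[Thm.~1.1]{GS20}, which holds for bounded measurable periodic coefficients,
\begin{equation}\label{eq:GS}
|\Pi_\eps-\bar\Pi|(z,w)\lesssim\eps\,(t-s)^{-1/2}H_{\Lambda(t-s)}(x-y).
\end{equation}
This rate gives an error $\eps/\delta^2$ in $a$, which explains the range in \cite{HS25}. The next lemma shows that the first order term cancels in the $L^2$ norm. It uses the classical Bloch decomposition, see \cite{BLP78,JKO94}, applied here to the propagator over one period.

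\begin{lemma}\label{lem:bloch}
For $\tau\ge3\eps^2$, uniformly in $z$,
\[
\Big|\,\|\Pi_\eps(z;t-\tau,\cdot)\|_{L^2}^2-\|\bar\Pi(z;t-\tau,\cdot)\|_{L^2}^2\Big|\lesssim\eps^2\tau^{-5/2}.
\]
\end{lemma}

\begin{proof}
For $\nu\in[-\pi,\pi]^3$ let $\cU^\nu_{t,s}$ be the propagator of $\partial_t-(\nabla+i\nu)\cdot A(\nabla+i\nu)$ on $L^2(\T^3)$. Let $N(\nu)$ be the squared norm of the functional $\varphi\mapsto(\cU^\nu_{t,s}\varphi)(x)$, and write $\sigma=t-s\ge3$.

The space $L^2(\T^3)$ is the orthogonal sum of the subspaces $\{e^{ik\cdot x}\varphi(x/\eps)\}$, where $k\in2\pi\Z^3$ and $\eps k\in[-\pi,\pi)^3$. Each of them is invariant under the evolution. Hence
\begin{equation}\label{eq:sumN}
\|\Pi_\eps(z;t-\tau,\cdot)\|_{L^2}^2=\sum_kN(\eps k),
\end{equation}
where $N$ is evaluated at the rescaled points, so that $\sigma=\tau/\eps^2$. We claim that
\begin{equation}\label{eq:N}
\big|N(\nu)-e^{-2\sigma\nu\cdot\bar A\nu}\big|\lesssim|\nu|^2e^{-c\sigma|\nu|^2}+e^{-c\sigma}.
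\end{equation}
Given this, the errors in \eqref{eq:sumN} add up to at most a multiple of $\eps^2\tau^{-5/2}+\eps^{-3}e^{-c\tau/\eps^2}\lesssim\eps^2\tau^{-5/2}$. The same bound holds for the frequencies of $\bar\Pi$ which are absent from the sum. This proves the lemma.

To show \eqref{eq:N}, write $\cU^\nu_{t,s}=\cU^\nu_{t,n_2}(\cU^\nu_{1,0})^n\,\cU^\nu_{n_1,s}$. Here $n_1,n_2$ are integers with $n_1-s\in[0,1)$ and $t-n_2\in[1,2)$, and $n=n_2-n_1$. The kernel of $\cU^\nu$ is the periodisation of $e^{-i\nu\cdot(x-y)}$ times the heat kernel on $\R^3$. By the Gaussian bound, the three operators $\cU^\nu_{t,n_2}$, $\cU^\nu_{1,0}$ and $\cU^\nu_{n_1,s}$ are therefore entire in $\nu$ and locally uniformly bounded. This holds on $L^2$, and for the first one also from $L^2$ to $L^\infty$. The energy estimate gives $\|\cU^\nu_{1,0}\|\le e^{-c|\nu|^2}$ for $\nu\in[-\pi,\pi]^3$. This proves \eqref{eq:N} outside any fixed neighbourhood of $\nu=0$.

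The operator $\cU^0_{1,0}$ fixes constants, preserves the mean and strictly contracts functions of mean zero. For small $\nu$, the operator $\cU^\nu_{1,0}$ thus has a simple eigenvalue $\zeta(\nu)$, analytic in $\nu$ with $\zeta(0)=1$, and the rest of its spectrum lies in a fixed smaller disc. It follows that
\[
N(\nu)=|\zeta(\nu)|^{2n}\,N_0(\nu)+O(e^{-cn}),
\]
where $N_0(0)=1$ and the derivatives of $N_0$ are bounded uniformly in $(t,x,s)$.

Replacing $\nu$ by $-\nu$ amounts to complex conjugation, so $|\zeta|$ and $N_0$ are even. Therefore $N_0=1+O(|\nu|^2)$ and $\log|\zeta|=-\nu\cdot\hat A\nu+O(|\nu|^4)$ for some symmetric matrix $\hat A$. For fixed $k$ and $\tau$, we have $N(\eps k)\to e^{-2\tau k\cdot\bar Ak}$ as $\eps\to0$, because $\Pi_\eps\to\bar\Pi$ in $L^2$. So $\hat A$ is the symmetric part of $\bar A$. Since $n=\sigma+O(1)$, we obtain \eqref{eq:N}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:const}, Item 3]
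By Item~2 it suffices to show that $a-\bar a_\delta$ and $b-\bar b_\delta$ tend to zero uniformly. For the heat kernel regularisation, $K(z,w)=\one_{t>s}e^{-(t-s)}\Pi_\eps(z;s-\delta^2,y)$. Thus Lemma~\ref{lem:bloch} gives
\[
|a-\bar a_\delta|\lesssim\eps^2\int_{\delta^2}^\infty\tau^{-5/2}\,d\tau\lesssim\eps^2/\delta^3.
\]

By \eqref{eq:GS}, the estimate \eqref{eq:KK} for $Q-\bar Q$ gains a factor $\eps\sigma^{-1/2}$. Hence $|Q-\bar Q|\lesssim\eps D^{-2}$, and
\[
\int|\Gamma Q^2-\bar\Gamma\bar Q^2|(z,w)\,dw\lesssim\eps\int G(z,w)\big((t-s)^{-1/2}D^{-2}+D^{-3}\big)\,dw\lesssim\eps/\delta.
\]
It remains to replace $f^\eps$ by $\bar f$ in $\int\bar\Gamma\bar Q^2f^\eps$. The error is at most $2\Lambda$ times the supremum, over shifts within one period cell, of the $L^1$ norm of the increment of $\bar\Gamma\bar Q^2$. This kernel is translation invariant, so \eqref{eq:K2} and \eqref{eq:cov} bound the error by a multiple of $(\eps/\delta)^\alpha$.
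\end{proof}

\subsection{The reversible case}

\begin{proof}[Proof of Theorem~\ref{thm:const}, Item 4]
We use a ground state transform. Let $L=-\nabla\cdot A^\eps\nabla$. Let $\mathcal B$ be the set of continuous, $\eps\Z^3$-periodic functions $\chi$ on $\T^3$ with $\langle\chi\rangle=1$ and $\|\chi-1\|\le\frac12$. For $\chi\in\mathcal B$, let $\Gamma_\chi$ be the kernel, with respect to Lebesgue measure, of the evolution generated by
\[
\partial_t+L_\chi+1,\qquad L_\chi=-\chi^{-2}\nabla\cdot\chi^2A^\eps\nabla.
\]
Operators of this form satisfy the Gaussian bounds and the H\"older estimate recalled in Section~\ref{sec:kernels}, with constants depending only on $\Lambda$ \cite{Sal92}. So the kernels $\Gamma_\chi$ are uniformly admissible. The functions $\Gamma_\chi(z,w)\chi(y)^{-2}$ are symmetric in $(x,y)$, and hence locally equicontinuous.

By the Lax--Milgram lemma, the resolvents of $L_\chi$ and $L_{\chi'}$ differ by $O(\|\chi-\chi'\|)$ on $L^2$, uniformly in $\eps$. Laplace transforms identify subsequential limits of the kernels. Therefore
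\begin{equation}\label{eq:chi}
\Gamma_\chi-\Gamma_{\chi'}\to0\text{ locally uniformly as }\|\chi-\chi'\|\to0,\text{ uniformly in }\eps.
\end{equation}

Let $\fc_\chi$ be the counterterm for the kernel $\Gamma_\chi$, the coupling $f^\eps\chi^2$ and the regularisation $\chi(x)^{-1}\rho(x,y)$. It is periodic and independent of time, and $\|\fc_\chi\|\lesssim1/\delta$. Define
\[
c_\chi=\langle f^\eps\chi^3\fc_\chi\rangle,\qquad\Psi(\chi)=1+L^{-1}\big(c_\chi\chi-f^\eps\chi^3\fc_\chi\big),
\]
where $L^{-1}$ acts on periodic functions of mean zero. By De Giorgi's estimate on the period cell, $\|\Psi(\chi)-1\|\lesssim\eps^2/\delta$, and $\Psi(\mathcal B)$ is precompact in the supremum norm. By \eqref{eq:chi} and dominated convergence, $\Psi$ is continuous. When $\eps^2/\delta$ is small, Schauder's theorem gives a fixed point $\chi\in\mathcal B$. We set $c_{\eps,\delta}=c_\chi$.

Since $A$ is symmetric and $L\chi$ is bounded, we have $\chi^{-1}L\chi=c_\chi-f^\eps\chi^2\fc_\chi$ and $L(\chi\varphi)=\chi L_\chi\varphi+\varphi L\chi$. Hence $u$ solves \eqref{eq:const} if and only if $\hat u=u/\chi$ solves
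\[
(\partial_t+L_\chi+1)\hat u=-f^\eps\chi^2(\hat u^3-\fc_\chi\hat u)+\chi^{-1}\xi_\rho,\qquad\hat u(0)=u_0/\chi.
\]
This is \eqref{eq:mild} for the kernel $\Gamma_\chi$. As $\eps^2/\delta\to0$, we have $\chi\to1$ uniformly. So $\Gamma_\chi\to\bar\Gamma$ by \eqref{eq:chi}, the couplings converge weak-$*$ to $\bar f$, and the regularisations form an approximate identity. Proposition~\ref{prop:general} shows that $\hat u=X+v$ converges to $\bar u$.

Finally, $u-\hat u=(\chi-1)X+(\chi-1)v$. The first term tends to zero by Lemma~\ref{lem:X}, and the second by the a priori bound.
\end{proof}

\end{document}
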